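\documentclass[12pt]{amsart}
\usepackage{amsmath,amscd,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{ques}{Question}
\theoremstyle{remark}
\newtheorem*{out}{Outline}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bS}{\mathbb S}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\fM}{\mathfrak M}

\begin{document}
\title{Stable moduli of finite complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

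\begin{abstract}
Fix $n\ge 2$. We show that the moduli space of finite $n$-dimensional complexes with an $n$-connected map to a space $B$, stabilized by wedge sum with $S^n$, has the homology of Waldhausen's $A(B)$. This determines the stable homology of the self-equivalences of every connected finite complex. It also shows that the limit over suspensions in the plus construction description of $A(B)$ is constant from $n=2$ on. In dimension one, we recover $A(*)$ from the automorphism groups of free nilpotent groups. The proofs rest on a vanishing theorem for the equivariant homology of moduli spaces of suspension structures.
\end{abstract}
\maketitle

\section{Introduction}

A family of spaces carries more information than the associated family of suspension spectra. Klein \cite{K} measures the difference by a moduli space $\fM_E$, whose points are based spaces $X$ with an equivalence $\Sigma^\infty X\simeq E$. When $E$ is $1$-connected there is a fibration sequence
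$$
\fM_E\to \coprod_X B\Aut_*(X)\to B\Aut(E)\, ,
$$
where $X$ runs through the $1$-connected homotopy types with suspension spectrum $E$, and $\Aut_*$ denotes based self-equivalences. Klein finds $\pi_0\fM_E$ in the metastable range and gives a spectral sequence for the higher homotopy groups. When $E$ is a sphere, these groups already involve all of its unstable homotopy. Experience with moduli of surfaces and graphs suggests that one should stabilize, and ask about homology instead.

\begin{ques}
What is the homology of $B\Aut_*(X)$ when $X$ has many wedge summands $S^n$? How much of it is lost on passing to the suspension spectrum?
\end{ques}

We answer both parts, in all degrees, for every connected finite complex $X$ and every $n\ge\max(2,\dim X)$. The basic result is a relative one.

Let $U\to B$ be a map of based spaces with $B$ connected. Let $\cM^n(U,B)$ be the moduli space of factorizations $U\to X\to B$ such that
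\begin{itemize}
\item up to homotopy, $X$ is obtained from $U$ by attaching finitely many cells of dimension $\le n$, and
\item $X\to B$ is $n$-connected.
\end{itemize}
We stabilize by $X\mapsto X\vee S^n$, sending the new sphere to the basepoint of $B$. Write $\cM^n_\infty(U,B)$ for the mapping telescope.

Let $A(B)$ be Waldhausen's $K$-theory space of finite retractive spaces over $B$, and let $A(B)_0$ be its base component. The retractive space $X\cup_UB$ defines a point $\chi(X)\in A(B)$, the {\it Euler characteristic}. Stabilization changes it by a translation, so $\chi$ extends to the telescope. Recall that a map is {\it acyclic} if it induces an isomorphism on homology for every local coefficient system on its target.

\begin{bigthm}[Stable Moduli]\label{thmA}
Let $n\ge2$, and assume that $\cM^n(U,B)$ is non-empty. Then
$$
\chi\colon \cM^n_\infty(U,B)\to A(B)
$$
is acyclic.
\end{bigthm}

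Consider the case $U=B$. Waldhausen \cite[Th.\ 2.2.1]{W2} describes $A(B)$ as the plus construction on a double limit of classifying spaces of self-equivalences of $B\vee\bigvee_gS^n$, in which $g$ and $n$ both tend to infinity. Theorem \ref{thmA} says that the limit over $n$ can be omitted. For example,
\begin{equation}\label{spheres}
\Z\times\Big(\colim_g B\Aut_*\big(\textstyle\bigvee_gS^n\big)\Big)^+\ \simeq\ A(*)\qquad\text{for every } n\ge2\, .
\end{equation}
The bound on $n$ is sharp. For $n=0$ and $n=1$ the left side is $QS^0$, by the theorems of Barratt--Priddy--Quillen and Galatius \cite{Ga}.
\medskip

The next result removes the reference map to $B$.

\begin{bigthm}[Self-equivalences]\label{thmB}
Let $X$ be a connected, based, finite complex of dimension $\le n$, where $n\ge2$. Let $B=\tau_{<n}X$ be its $(n{-}1)$-st Postnikov section, and put $X_g=X\vee\bigvee_gS^n$. There is a commutative square
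$$
\begin{CD}
\colim_g B\Aut_*(X_g) @>>> (A(B)_0)_{h\Aut_*(B)}\\
@V\Sigma^\infty VV @VVV\\
\colim_g B\Aut(\Sigma^\infty X_g) @>>> A(*)_0\times B\Aut(\tau_{<n}\Sigma^\infty B)
\end{CD}
$$
whose horizontal maps are acyclic. The right vertical map is induced by $B\to *$ and by the functor $\tau_{<n}\Sigma^\infty$.
\end{bigthm}

Thus the stable homology depends only on the $(n{-}1)$-type of $X$. When $X$ is a wedge of $n$-spheres, nothing is lost on passing to spectra, although for $g\geq 1$ the map $B\Aut_*(X_g)\to B\Aut(\Sigma^\infty X_g)$ is only $n$-connected.
\medskip

Our third result shows that \eqref{spheres} does hold for $n=1$ if free groups are approximated by nilpotent ones. Let $\pi_{g,c}$ be the free nilpotent group of rank $g$ and class $c\ge1$. Let $R_c$ be the ring spectrum whose $m$-th space is the free simplicial nilpotent group of class $c$ on the based simplicial set $S^m$ (see Schwede \cite{Sc}). For instance, $R_1=H\Z$.

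\begin{bigthm}[Nilpotent Groups]\label{thmC}
There is an acyclic map
$$
\colim_g B\Aut(\pi_{g,c})\to K(R_c)_0\, .
$$
Moreover, $\colim_gH_i(\Aut(\pi_{g,c});\Z)\cong H_i(A(*)_0;\Z)$ whenever $2^i\le c+1$.
\end{bigthm}

\subsection*{Remarks}
The points of $\fM_E$ have been studied through coalgebra structures; see Heuts \cite{H}, Yuan \cite{Y}, and the recent papers \cite{Ne,Ni}. We make no use of those descriptions.

Theorems \ref{thmA} and \ref{thmB} are modeled on the results of Galatius and Randal-Williams for even-dimensional manifolds \cite{GRW}, with $A(B)$ in place of a Thom spectrum. The statement about path components goes back to Whitehead \cite{Wh}. In degrees below $n$, \eqref{spheres} follows from Waldhausen's theorem and Freudenthal's. Its rational form is accessible by invariant theory, as in the work of Berglund and Madsen \cite{BM}. I know of no earlier integral result in all degrees for any fixed $n\ge2$.

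Szymik proved homological stability for the groups $\Aut(\pi_{g,c})$ and computed their stable rational homology \cite{Sz1,Sz2}. Bohmann and Szymik studied the resulting tower of $K$-theories \cite{BS}. Theorem \ref{thmC} gives the integral answer and identifies the limit of the tower.

Several ingredients have precedents. The shearing argument in \S3 adapts one of Quillen's \cite{Gr}. For general linear groups of discrete rings, the vanishing theorem of \S4 is contained in work of Betley and Scorichenko (see \cite{FP}). The idea of reading off twisted homology by varying the target of a moduli problem appears in Randal-Williams \cite{RW2}. The tower in \S5 is a fiberwise version of the one in \cite[\S6]{K}.

\begin{out}
\S2 fixes conventions and lists the results we quote. In \S3 we prove the analogue of Theorem \ref{thmA} for modules. In \S4 we deduce that certain twisted homology groups vanish, and obtain a criterion for comparing moduli spaces. Theorems \ref{thmA}, \ref{thmB} and \ref{thmC} are proved in \S5, \S6 and \S7. Examples are given in \S8, and \S9 records what remains open.
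\end{out}

\section{Preliminaries}

\subsection*{Conventions}
We work in $\infty$-categories, so limits, colimits and fibers are the homotopy invariant ones. The {\it moduli space} of a class of objects is the $\infty$-groupoid they span. Its components are the classifying spaces of their automorphism groups. If a space $\mathcal X$ has a stabilization self-map, $\mathcal X_\infty$ denotes the telescope.

A spectrum is {\it $d$-connective} if its homotopy vanishes in degrees $<d$, and {\it connective} if it is $0$-connective. A map is {\it $d$-connected} if its fibers are $(d{-}1)$-connected. The sphere spectrum is $\bS$, and $Q=\Omega^\infty\Sigma^\infty$.

\subsection*{Acyclic maps}
A map is acyclic if and only if its fibers have the integral homology of a point (see \cite{Ra}). Hence a map over a base is acyclic if and only if it is so on each fiber. Acyclic maps are closed under composition, under products with a fixed space, and under colimits of maps.

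\subsection*{Modules}
Let $R$ be a connective ring spectrum such that $\pi_0R$ admits a ring map to $\Z$. An $R$-module is {\it finite} if it is built from finitely many cells $\Sigma^iR$. Put $C^\vee=\map_R(C,R)$. We write $\dim C\le0$ if $C$ is finite and $C^\vee$ is connective. A connective module with $\dim C\le0$ is projective and finite, so it is stably free.

Let $\cF$ be the moduli space of finitely generated stably free modules. It is an $E_\infty$-monoid under direct sum, and we stabilize it by adding $R$. Let $K(R)$ be the $K$-theory space of finite modules, so that $\pi_0K(R)=\Z$. The map $\cF\to K(R)$ is a group completion \cite[Ch.\ VI]{EKMM}. By the group completion theorem in the form of \cite{RW1},
\begin{equation}\label{gc}
\cF_\infty\to K(R)\quad\text{is acyclic.}
\end{equation}
When $R=\Sigma^\infty_+\Omega B$, modules are local systems of spectra on $B$, and $K(R)\simeq A(B)$ \cite[Ch.\ VI]{EKMM}.

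\subsection*{Three towers}
We use the following towers, each natural in its input.

(T1) {\it The identity functor} \cite{Go,J}; see also \cite[\S6]{K}. For based spaces $Y$ there are compatible maps $Y\to P_kY$, with $P_1=Q$, and fibration sequences
$$
P_kY\to P_{k-1}Y\to\Omega^\infty\Sigma\big(W_k\wedge_{h\Sigma_k}(\Sigma^\infty Y)^{\wedge k}\big)\, .
$$
The underlying spectrum of $W_k$ is a finite wedge of $(1{-}k)$-spheres. If $Y$ is $(n{-}1)$-connected and $n\ge2$, then $Y\to P_kY$ is $((k{+}1)(n{-}1)+1)$-connected.

(T2) {\it The functor $\Sigma^\infty\Omega^\infty$} \cite{AK}; see also \cite[\S3]{K}. For a $1$-connective spectrum $N$, the spectrum $\Sigma^\infty\Omega^\infty N$ is the limit of a tower with layers $(N^{\wedge k})_{h\Sigma_k}$, $k\ge1$. In particular, if $N$ is $s$-connective and $s\ge1$, the counit $\Sigma^\infty\Omega^\infty N\to N$ is $2s$-connected.

(T3) {\it The Eilenberg--Moore tower} \cite{Bo}. Let $Y\to Y'\to Z$ be a fibration sequence of based spaces, with $Z$ simply connected. Then $\Sigma^\infty Y$ is the limit of a tower with bottom stage $\Sigma^\infty Y'$ and further layers $\Sigma^{-q}\Sigma^\infty(Y'_+\wedge Z^{\wedge q})$, $q\ge1$.

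In (T2) and (T3), the layer with index $q$ is $q$-connective. So the map to the $q$-th stage is $(q{+}1)$-connected.

\section{Moduli of modules}

Fix an $R$-module $T$. Let $\cL(T)$ be the moduli space of maps $x=(C\to T)$ such that $\dim C\le0$ and the fiber $F$ is connective. The monoid $\cF$ acts on $\cL(T)$: a module $P$ acts by adding the zero map $P\to T$. We stabilize by adding $R$. The rule $\chi(x)=[C]$ defines an $\cF$-equivariant map $\cL(T)\to K(R)$.

\begin{thm}\label{linear}
If $\cL(T)$ is non-empty, then $\chi\colon\cL_\infty(T)\to K(R)$ is acyclic.
\end{thm}

The following observation lets us vary $T$.

\begin{lem}\label{cone}
Let $P\to T$ be a map with $\dim\Sigma P\le0$ and cofiber $T/P$. The moduli space of objects $(C\to T)\in\cL(T)$ equipped with a lift $P\to C$ is $\cF$-equivariantly equivalent to $\cL(T/P)$. The equivalence changes $\chi$ by a translation.
\end{lem}

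\begin{proof}
Factorizations $P\to C\to T$ of the given map are equivalent to maps $C'\to T/P$. One direction is $C'=C/P$, and the other is pullback along $T\to T/P$. The fiber $F$ is unchanged. Since $P$ and $\Sigma P$ both have dimension $\le0$, we have $\dim C\le0$ if and only if $\dim C'\le0$. The last assertion is the additivity theorem.
\end{proof}

We prove Theorem \ref{linear} in three steps. Write $\cL=\cL(T)$, and let
$$
\bar\cL=\bar\cL(T)=B(\cL,\cF,*)
$$
be the two-sided bar construction.

\subsection*{Step 1}
{\it It suffices to show that $\bar\cL$ has the homology of a point.}

We have $\cL_\infty\simeq B(\cL,\cF,\cF_\infty)$. By \eqref{gc}, the map from this space to $B(\cL,\cF,K(R))$ is a colimit of acyclic maps, so it is acyclic. Since $\cF$ acts on $K(R)$ by equivalences, $B(\cL,\cF,K(R))$ fibers over $\bar\cL$ with fiber $K(R)$. The map $(x,k)\mapsto\chi(x)+k$ restricts to a translation on each fiber, so it trivializes the fibration. We obtain an acyclic map $\cL_\infty\to\bar\cL\times K(R)$ whose second component is $\chi$. The claim follows.

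\subsection*{Step 2}
{\it The case where $T$ is connective.}

Here $\cL$ consists of the maps from a stably free module to $T$ which are onto on $\pi_0$. Let $\cL'$ be the moduli space of all maps from a finitely generated stably free module to $T$. It is an $E_\infty$-monoid under direct sum. Let $i\colon\cF\to\cL'$ be the inclusion of the zero maps, and let $p\colon\cL'\to\cF$ take the source. Then $\bar\cL'=B(\cL',\cF,*)$ is the cofiber of $i$ in $E_\infty$-monoids. It contains $\bar\cL$ as a union of components which is closed under addition.

If $x,x'\in\cL$, then $x'$ factors through $x$, because its source is projective. A change of basis therefore gives $x\oplus x'\simeq x\oplus ip(x')$. By symmetry, $x\oplus x'\simeq ip(x)\oplus x'$. Hence $\bar\cL$ is connected.

When $x'=x$ the change of basis is canonical. The shear automorphism of $C\oplus C$ gives an equivalence
$$
x\oplus x\ \simeq\ x\oplus ip(x)\, ,
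$$
natural in $x\in\cL'$ and in $T$. It is symmetric monoidal, since it comes from a natural equivalence of coproduct-preserving functors. Applying naturality to $0\to T$, we see that $1+1\simeq1+ip$ as endomorphisms of the arrow $i$ of $E_\infty$-monoids. The endomorphism $ip$ factors through the identity arrow of $\cF$, whose cofiber is zero. Passing to cofibers, we find that the map $x\mapsto x+x$ of $\bar\cL$ is homotopic to the identity.

Suppose that $k\ge1$ is the least positive integer with $H_k(\bar\cL;\Z)\ne0$. Let $\alpha$ be the endomorphism of this group given by adding a fixed point of $\bar\cL$. As $\bar\cL$ is connected, $\alpha$ does not depend on the point, and associativity gives $\alpha^2=\alpha$. By the K\"unneth theorem and commutativity, $x\mapsto x+x$ induces $2\alpha$. Thus $2\alpha=1$, and $\alpha=2\alpha^2=2\alpha$. This forces $1=0$ on $H_k(\bar\cL;\Z)$, a contradiction.

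\subsection*{Step 3}
{\it The general case.}

For any $(C\to T)\in\cL$, the map $\pi_jC\to\pi_jT$ is an isomorphism when $j<0$. Hence $T$ is $(-m)$-connective for some $m\ge0$, and we induct on $m$.

Let $m\ge1$. Then $\pi_{-m}T$ is finitely generated over $\pi_0R$, being the bottom homotopy group of a finite module. Choose a map $P=\Sigma^{-m}R^r\to T$ which is onto on $\pi_{-m}$. It lifts to $C$ for every object of $\cL$.

Let $\cL_q$ be the moduli space of objects of $\cL$ equipped with $q+1$ lifts of $P$. Then $\cL_\bullet$ is the \v Cech nerve of $\cL_0\to\cL$. This map is onto on $\pi_0$, so $|\cL_\bullet|\simeq\cL$, compatibly with the action of $\cF$. By Lemma \ref{cone}, $\cL_q\simeq\cL(T_q)$ with $T_q=T/P^{\oplus(q+1)}$. The module $T_q$ is $(1{-}m)$-connective. By induction, each $B(\cL_q,\cF,*)$ has the homology of a point, and therefore so does the realization $\bar\cL$. This proves Theorem \ref{linear}.

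\section{Twisted coefficients}

Fix an object $(C\to T)\in\cL(T)$ with fiber $F$. Put $C_g=C\oplus R^g$ and $F_g=F\oplus R^g$, and let $L_g$ be the automorphism group of $C_g\to T$. Then $\colim_gBL_g$ is a component of $\cL_\infty(T)$. It maps acyclically to a component of $K(R)$, which we identify with $K(R)_0$ by translation.

A {\it sequence $G$ over $L$} is a sequence of connected spaces $BG_0\to BG_1\to\cdots$ with compatible maps $BG_g\to BL_g$. A {\it $G$-system} $N$ consists of spectra $N_g$ with $G_g$-action, together with $G_g$-equivariant maps $N_g\to N_{g+1}$. Systems of spaces are defined in the same way. Limits, colimits and smash products of systems are formed termwise.

Let $\Lambda$ be a local system of abelian groups on $K(R)_0$, regarded as a local system of Eilenberg--Mac~Lane spectra. Define
$$
H^G(N)=\colim_g\,(\Lambda\wedge N_g)_{hG_g}\, .
$$
The choice of $\Lambda$ is arbitrary, and we omit it from the notation.

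The basic examples of systems are the mixed tensor powers
$$
N^{a,b}_g=(C_g^\vee)^{\wedge a}\wedge F_g^{\wedge b}\, ,
$$
with smash products taken over $\bS$. The structure maps are extension by zero on $C_g^\vee$ and inclusion on $F_g$. These systems are connective.

\subsection*{The vanishing theorem}

\begin{thm}\label{vanish}
If $a\ne b$, then $H^L(N^{a,b})\simeq0$.
\end{thm}

\begin{proof}
Fix $s\ge1$. For finite sets $I$ and $J$, put $M=\Sigma^sR^I$ and $P=\Sigma^{-s}R^J$. Let $\cL^{I,J}$ be the moduli space of objects of $\cL(T)$ equipped with maps $C\to M$ and $P\to F$. Composition defines a map
$$
\cL^{I,J}\to\Map_R(P,M)=Z^{I\times J},\qquad Z=\Omega^\infty\Sigma^{2s}R\, ,
$$
which commutes with stabilization. Its target is connected.

We identify the fiber over zero. Since $M$ is $1$-connective, the fiber of $C\to T\oplus M$ is connective if and only if $F$ is. So the fiber over zero classifies objects of $\cL(T\oplus M)$ with a lift of the zero map $P\to T\oplus M$. By Lemma \ref{cone}, it is $\cL(T\oplus M\oplus\Sigma P)$. Theorem \ref{linear}, applied fiberwise, shows that
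$$
\cL^{I,J}_\infty\to K(R)\times Z^{I\times J}
$$
is acyclic. Restrict to our component of $K(R)$ and take homology with coefficients in $\Lambda$. This gives an equivalence
\begin{equation}\label{cube}
H^L\Big(\Sigma^\infty_+\big((\Omega^\infty\Sigma^sC^\vee)^I\times(\Omega^\infty\Sigma^sF)^J\big)\Big)\ \simeq\ H^L(\bS)\wedge\Sigma^\infty_+Z^{I\times J}\, .
\end{equation}
It is natural for the projections which forget elements of $I$ and $J$.

Now let $|I|=a$ and $|J|=b$. Take total fibers in \eqref{cube} over the cube of all pairs of subsets of $I$ and $J$. For a based space $Y$ and a finite set $S$, there is a splitting
$$
\Sigma^\infty_+Y^S\simeq\bigvee_{S'\subset S}\Sigma^\infty Y^{\wedge S'}
$$
which is natural for projections. The total fiber on the right of \eqref{cube} is therefore $H^L(\bS)$ smashed with the wedge of the $\Sigma^\infty Z^{\wedge S'}$, where $S'\subset I\times J$ projects onto both $I$ and $J$. Each such $S'$ has at least $\max(a,b)$ elements. Since $a\ne b$, we have $2\max(a,b)\ge a+b+1$. So this total fiber is $s(a+b+1)$-connective.

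The total fiber on the left is
$$
H^L\big((\Sigma^\infty\Omega^\infty\Sigma^sC^\vee)^{\wedge a}\wedge(\Sigma^\infty\Omega^\infty\Sigma^sF)^{\wedge b}\big)\, .
$$
By (T2), the counits give an $s(a+b+1)$-connected map from it to $\Sigma^{s(a+b)}H^L(N^{a,b})$. It follows that $H^L(N^{a,b})$ is $s$-connective. As $s$ was arbitrary, it vanishes.
\end{proof}

\subsection*{Positive systems}
Let $G$ be a sequence over $L$.

\begin{defn}
The class $\cP=\cP(G)$ of {\it positive} systems is the smallest class of connective $G$-systems which
\begin{itemize}
\item contains $N^{a,b}$ for $0\le a<b$;
\item is closed under colimits and extensions;
\item contains $N$ whenever, for every $d$, there is a $d$-connected map from $N$ to a member of the class.
\end{itemize}
\end{defn}

In particular $\Sigma\cP\subset\cP$. The class $\cP$ is also closed under homotopy orbits, and under smashing with a fixed connective spectrum, since these are colimits.

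\begin{lem}\label{closure}
\begin{enumerate}
\item $\cP$ is closed under smash products.
\item If $N\in\Sigma^\ell\cP$ and $\ell\ge1$, then $\Sigma^\infty\Omega^\infty N\in\Sigma^\ell\cP$.
\item Let $Y\to Y'\to\Omega^\infty\Sigma N$ be a fibration sequence of $G$-systems of based spaces. If $N\in\Sigma\cP$ and $\Sigma^\infty Y'\in\cP$, then $\Sigma^\infty Y\in\cP$.
\end{enumerate}
\end{lem}

\begin{proof}
The generators are closed under smash products. Smashing with a connective system preserves colimits, extensions and $d$-connected maps. Arguing one variable at a time gives (1).

By (1), the layers of (T2) lie in $\Sigma^\ell\cP$. This gives (2).

For (3), put $Z=\Omega^\infty\Sigma N$. It is simply connected, and $\Sigma^{-1}\Sigma^\infty Z\in\cP$ by (2). The layers $(\bS\vee\Sigma^\infty Y')\wedge(\Sigma^{-1}\Sigma^\infty Z)^{\wedge q}$ of (T3) are then positive by (1).
\end{proof}

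\subsection*{A comparison criterion}
Call $G$ {\it good} if $\colim_gBG_g\to K(R)_0$ is acyclic and $H^G(N^{a,b})\simeq0$ for all $a<b$ and all $\Lambda$. By Theorems \ref{linear} and \ref{vanish}, $L$ is good.

Let $G\to G'$ be a map of sequences over $L$, and let $\fM_g$ be the fiber of $BG_g\to BG'_g$. The spaces $\fM_g$ form a $G'$-system. On restriction to $G$ they acquire an invariant basepoint.

\begin{prop}\label{compare}
If $G'$ is good and $\Sigma^\infty\fM\in\Sigma\cP(G)$, then $G$ is good.
\end{prop}

\begin{proof}
Let $\bar N$ be the $G'$-system $\fib(\Sigma^\infty_+\fM\to\bS)$. Its restriction to $G$ is $\Sigma^\infty\fM$. For every $G'$-system $N$ we have $H^G(N)\simeq H^{G'}(\Sigma^\infty_+\fM\wedge N)$, so there is a cofibration sequence
\begin{equation}\label{seq}
H^{G'}(\bar N\wedge N)\to H^G(N)\to H^{G'}(N)\, .
\end{equation}
Let $\cP'$ be the class of $G'$-systems whose restriction to $G$ is positive. If $N\in\cP'$, then $\bar N\wedge N\in\Sigma\cP'\subset\cP'$ by Lemma \ref{closure}(1).

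We show by induction on $d$ that $H^G$ takes $d$-connective values on $\cP(G)$. This is clear for $d=0$. Assume it for $d$.

First, $H^{G'}$ takes $d$-connective values on $\cP'$. Indeed, its values are connective. If they are all $e$-connective for some $e<d$, then \eqref{seq} shows that they are all $(e{+}1)$-connective.

Now take $N=N^{a,b}$ with $a<b$. Since $G'$ is good, \eqref{seq} gives $H^G(N)\simeq H^{G'}(\bar N\wedge N)$. This is $(d{+}1)$-connective, because $\bar N\wedge N\in\Sigma\cP'$. The connective systems on which $H^G$ is $(d{+}1)$-connective are closed under the operations which define $\cP(G)$. This completes the induction.

Thus $H^G$ vanishes on $\cP(G)$, and $H^{G'}$ vanishes on $\cP'$. In particular $H^{G'}(\bar N)\simeq0$. Taking $N=\bS$ in \eqref{seq} gives $H^G(\bS)\simeq H^{G'}(\bS)$ for every $\Lambda$. Hence $\colim_gBG_g\to K(R)_0$ is acyclic.
\end{proof}

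\section{Proof of Theorem \ref{thmA}}

We compare $\cM=\cM^n(U,B)$ with a moduli space of modules. The fiber of the comparison is a fiberwise moduli space of suspension structures, and we check that it satisfies Proposition \ref{compare}.

\subsection*{Linearization}
Let $R=\Sigma^\infty_+\Omega B$. For a space $X$ over $B$ with fibers $X_b$, let $\bS[X]$ be the $R$-module $b\mapsto\Sigma^\infty_+X_b$. For $X\in\cM$, put
$$
C=\Sigma^{-n}(\bS[X]/\bS[U]),\qquad T=\Sigma^{-n}(\bS[B]/\bS[U])\, .
$$
Then $\dim C\le0$. The fiber $F$ of $C\to T$ is given by
$$
\Sigma^nF_b=\fib(\Sigma^\infty_+X_b\to\bS)\, ,
$$
and it is connective because $X_b$ is $(n{-}1)$-connected. We obtain a map $\cM\to\cL(T)$ which commutes with stabilization. It commutes with $\chi$, up to the self-equivalence of $K(R)=A(B)$ induced by $\Sigma^{-n}$.

\subsection*{Spaces of sections}
Let $X,X'\in\cM$, with associated modules $C,F$ and $C',F'$, and write $p\colon X\to B$ for the structure map. By obstruction theory there is a map $f\colon X\to X'$ under $U$ and over $B$. For $x\in X$, let $Y_x$ be the fiber of $X'\to B$ over $p(x)$, based at $f(x)$. The basepoint gives a natural equivalence $\Sigma^\infty Y_x\simeq\Sigma^nF'_{p(x)}$.

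For a reduced functor $\Phi$ on based spaces, let $\Gamma(\Phi)$ be the based space of sections of $x\mapsto\Phi(Y_x)$ which are trivial over $U$. Then $\Gamma(\mathrm{id})$ is the space of maps $X\to X'$ under $U$ and over $B$, based at $f$.

For any $R$-module $M$, the space of sections of $x\mapsto\Omega^\infty M_{p(x)}$ which are trivial over $U$ is
\begin{equation}\label{sections}
\Omega^\infty\map_R(\Sigma^nC,M)\ \simeq\ \Omega^\infty\Sigma^{-n}(C^\vee\wedge M)_{h\Omega B}\, .
\end{equation}
The equivalence holds because $C$ is finite. In particular $\Gamma(Q)\simeq\Map_R(C,F')$. Adding the map induced by $f$ identifies this with the space of maps $C\to C'$ over $T$. Under these identifications, $\Gamma(\mathrm{id})\to\Gamma(Q)$ is linearization.

The map $Y_x\to QY_x$ is $(2n{-}1)$-connected, so $\Gamma(\mathrm{id})\to\Gamma(Q)$ is $(n{-}1)$-connected. Since $n\ge2$, linearization is fully faithful on homotopy categories. Therefore $\pi_0\cM_\infty\to\pi_0\cL_\infty(T)\cong\Z$ is injective. Its image is non-empty and invariant under shifts in both directions, so it is bijective. We may now treat one component at a time.

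\subsection*{The tower}
Fix $X\in\cM$. Let $G_g$ be the automorphism group of $X_g=X\vee\bigvee_gS^n$ under $U$ and over $B$. This gives a sequence $G$ over the sequence $L$ of \S4. By the previous paragraph, $G_g\to L_g$ is $1$-connected, so the fiber $\fM_g$ of $BG_g\to BL_g$ is connected. When $U=B=*$, it is Klein's moduli space of the spectrum $\Sigma^\infty X_g$.

Apply the construction $\Gamma$ with $f$ the identity of $X_g$. As $g$ varies, each $\Gamma(\Phi)$ becomes a $G$-system of based spaces, naturally in $\Phi$. Its structure maps are induced by the inclusions of fibers, followed by extension by the basepoint over the new sphere. On $\Gamma(\mathrm{id})$ they are $h\mapsto h\vee\mathrm{id}$, and the action is conjugation. Hence
$$
J:=\Omega\fM\ \simeq\ \fib\big(\Gamma(\mathrm{id})\to\Gamma(Q)\big)
$$
as $G$-systems of based spaces.

Put $J^k=\fib(\Gamma(P_k)\to\Gamma(Q))$, so that $J^1\simeq *$. By (T1), the map $J\to J^k$ is $k(n{-}1)$-connected, for every $g$. By (T1) and \eqref{sections}, there are fibration sequences
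$$
J^k\to J^{k-1}\to\Omega^\infty\Sigma N_k\qquad(k\ge2)\, ,
$$
in which
$$
N_k=\Sigma^{-n}\big(W_k\wedge C^\vee\wedge(\Sigma^nF)^{\wedge k}\big)_{h(\Omega B\times\Sigma_k)}\, .
$$
The action of $\Omega B\times\Sigma_k$ is an action on a $G$-system. If we forget it, that system is a finite wedge of copies of $\Sigma^eN^{1,k}$, where
$$
e=-n+(1-k)+nk=(k-1)(n-1)\ge1\, .
$$
Since $k>1$, the system $N^{1,k}$ is positive. Therefore $N_k\in\Sigma\cP$.

\subsection*{Completion of the proof}
By Lemma \ref{closure}(3) and induction, $\Sigma^\infty J^k\in\cP$ for all $k$. The connectivity of $J\to J^k$ tends to infinity, so $\Sigma^\infty J\in\cP$.

Since $\fM$ is connected, it is naturally the classifying space of $J=\Omega\fM$. The bar filtration of $\Sigma^\infty\fM$ has quotients $\Sigma^q(\Sigma^\infty J)^{\wedge q}$ for $q\ge1$. Hence $\Sigma^\infty\fM\in\Sigma\cP$.

Proposition \ref{compare} now shows that $G$ is good. So $\chi$ maps the component $\colim_gBG_g$ of $\cM_\infty$ acyclically to a component of $A(B)$. This proves Theorem \ref{thmA}.

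\section{Proof of Theorem \ref{thmB}}

Since $B$ has no homotopy in degrees $\ge n$, an $n$-connected based map $X'\to B$ is the same as a based equivalence $\tau_{<n}X'\simeq B$. Therefore $\cM^n(*,B)_{h\Aut_*(B)}$ is the moduli space of based finite complexes of dimension $\le n$ which have $(n{-}1)$-type $B$. The space $\colim_gB\Aut_*(X_g)$ is a component of its telescope.

The stabilization map and $\chi$ are natural in the based space $B$. So is the class of $B\vee S^n$, which generates $\pi_0A(B)$. Thus the acyclic map of Theorem \ref{thmA} is $\Aut_*(B)$-equivariant, and the components of $A(B)$ are equivariantly equivalent to one another. Passing to homotopy orbits and restricting to one component gives the top map of the square.

For the bottom map, take $R=\bS$ and $T=\Sigma^{-n}\tau_{<n}\Sigma^\infty X$. Then $\cL(T)_{h\Aut(T)}$ is the moduli space of finite spectra $C$ with $\dim C\le0$ such that $\tau_{<0}C$ is equivalent to $T$. The map $\chi(x)=[C]$ is invariant under $\Aut(T)$. Theorem \ref{linear} therefore gives an acyclic map
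$$
\colim_gB\Aut(\Sigma^\infty X_g)\to A(*)_0\times B\Aut(T)\, .
$$

Finally, $\tau_{<n}\Sigma^\infty X\simeq\tau_{<n}\Sigma^\infty B$ because $X\to B$ is $n$-connected. The map $A(B)\to A(*)$ carries the class of $X\vee B$ to that of $\Sigma^\infty X$, naturally in $X$. Hence the square commutes.

\section{Proof of Theorem \ref{thmC}}

We apply \S4 with $R=R_c$, $T=0$ and $C=0$, so that $L_g=GL_g(R_c)$. The tower (T1) is replaced by the lower central series.

\subsection*{Step 1}
For $j\le c$ and $m\ge0$, let $\pi_{g,j}\wedge S^m$ be the free simplicial nilpotent group of class $j$ on the based simplicial set $\bigvee_gS^m$. It is the $m$-fold suspension of $\pi_{g,j}$ among such groups. Let $M^m_j$ be its simplicial monoid of self weak equivalences; we suppress $g$ from the notation. Then
$$
M_j^0=\Aut(\pi_{g,j}),\qquad M_j^\infty:=\colim_mM_j^m\simeq GL_g(R_j)\, .
$$
The second formula expresses the fact that $R_j$ is the endomorphism ring of the stabilized free object on one generator \cite{Sc}.

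Put $V=\Z^g$ and $V[m]=V\otimes\tilde\Z[S^m]$. Let $\Lie_j$ be the degree $j$ part of the free Lie ring, applied degreewise. By the Magnus--Witt theorem, for $j\ge2$ there is a central extension
$$
\Lie_j(V[m])\to\pi_{g,j}\wedge S^m\to\pi_{g,j-1}\wedge S^m\, .
$$
By induction, a self-map is a weak equivalence if and only if it induces one on $V[m]$.

The map $M_j^m\to M_{j-1}^m$ is a fibration, since surjections of simplicial groups are fibrations. It is onto on $\pi_0$. For $m=0$ this follows from freeness, and for $m\ge1$ both groups of components are $GL_g(\Z)$. Its fiber over the identity consists of the maps $x\mapsto x\cdot h(x)$, where $h$ lies in the simplicial abelian group
$$
\Map\big(V[m],\Lie_j(V[m])\big)\, .
$$
Composition corresponds to addition, because each $h$ vanishes on commutators. This description is compatible with increasing $g$ and with conjugation by $M_j^0$. Increasing $m$ corresponds to the assembly map $\Sigma\Lie_j(V[m])\to\Lie_j(V[m{+}1])$.

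Regard $\Lie_j$ as a functor on connective $H\Z$-modules, and define
$$
\Phi_j(V)=\fib\Big(\Lie_j(V)\to\colim_m\Sigma^{-m}\Lie_j(V[m])\Big)\, .
$$
Comparing the cases $m=0$ and $m=\infty$, we find that the based fiber of
\begin{equation}\label{nil}
BM_j^0\to BM_{j-1}^0\times_{BM_{j-1}^\infty}BM_j^\infty
\end{equation}
is $\Omega^\infty\Sigma\Hom(V,\Phi_j(V))$, with $M_j^0$ acting through $GL(V)$.

\subsection*{Step 2}
The functor $\Lie_j$ is polynomial of degree $j$ on free abelian groups, so its derived functor is $j$-excisive (see \cite[\S2]{BGMN}). Thus it has a finite Goodwillie tower, and $\Phi_j$ is the fiber of the map to the first stage. It follows that $\Phi_j(V)$ has a natural finite filtration with quotients
\begin{equation}\label{layers}
\big(\partial_k\otimes_{H\Z^{\wedge k}}V^{\wedge k}\big)_{h\Sigma_k},\qquad 2\le k\le j\, ,
\end{equation}
where $\partial_k$ is the multilinearized $k$-th cross-effect of $\Lie_j$, evaluated at $(\Z,\dots,\Z)$.

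The spectrum $\partial_k$ is connective. Indeed, the cross-effect takes connective values, is reduced in each variable, and preserves realizations. So it raises connectivity by one with each suspension of each variable. In particular $\Phi_j(V)$ is connective, and the fiber of \eqref{nil} is connected.

\subsection*{Step 3}
For $1\le j\le c$, define a sequence $G^j$ over $L$ by
$$
BG^j=BM_j^0\times_{BM_j^\infty}BM_c^\infty\, .
$$
Since $M_1^0\simeq GL_g(\Z)\simeq M_1^\infty$, we have $G^1=L$. Also $G^c_g=\Aut(\pi_{g,c})$. The map $BG^j\to BG^{j-1}$ is a base change of \eqref{nil}. Hence the spaces $BG^j$ are connected, and the based fiber is $\fM=\Omega^\infty\Sigma N$ with
$$
N=\Hom(V,\Z)\otimes_{H\Z}\Phi_j(V)\, .
$$

As systems, $V=H\Z\otimes_RF$ and $\Hom(V,\Z)=C^\vee\otimes_RH\Z$. Write all the relative tensor products here and in \eqref{layers} as bar constructions. This shows that $N$ is obtained by colimits and extensions from the systems $N^{1,k}$, $k\ge2$, smashed with fixed connective spectra. Thus $N\in\cP(G^j)$, and $\Sigma^\infty\fM\in\Sigma\cP(G^j)$ by Lemma \ref{closure}(2).

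By Proposition \ref{compare} and induction on $j$, every $G^j$ is good. The case $j=c$ is the first assertion of the theorem.

For the second, we use Curtis's theorem \cite{C}: the $r$-th term of the lower central series of an $\ell$-connected free simplicial group, $\ell\ge0$, is $(\ell+\lfloor\log_2r\rfloor)$-connected. Apply it to the free simplicial group on $S^m$, which is a model for $\Omega S^{m+1}$, and let $m$ tend to infinity. We find that $\bS\to R_c$ is $e$-connected, where $e=\lfloor\log_2(c+1)\rfloor\ge1$. An $e$-connected map of connective ring spectra induces an $(e{+}1)$-connected map on $K$-theory \cite{W1}. Hence $A(*)_0\to K(R_c)_0$ is a homology isomorphism in degrees $\le e$. This proves Theorem \ref{thmC}.

\section{Illustrations}

\subsection*{Wedges of spheres}
By \eqref{spheres} and Rognes's calculations \cite{Ro}, the plus construction on $\colim_gB\Aut_*(\bigvee_gS^n)$ has the following homotopy groups, for every $n\ge2$.
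$$
\begin{array}{c|ccccc}
i&1&2&3&4&5\\ \hline
\pi_i&\Z/2&\Z/2&\Z/24\oplus\Z/2&0&\Z
\end{array}
$$
The same values hold for $\colim_gB\Aut(\pi_{g,c})$ when $c\ge31$. By Theorem \ref{thmC} and \cite{Ga}, the maps from the automorphism groups of free groups to those of their nilpotent quotients induce, after plus construction and in the limit over $g$ and $c$, the unit map $Q_0S^0\to A(*)_0$.

\subsection*{Two-complexes}
Let $X$ be a connected finite $2$-complex with fundamental group $\pi$. By Theorem \ref{thmB}, the space $\colim_gB\Aut_*(X\vee\bigvee_gS^2)$ has the homology of $(A(B\pi)_0)_{h\Aut(\pi)}$. In particular its first homology group is
$$
K_1(\Z\pi)_{\Aut(\pi)}\oplus H_1(\Aut(\pi);\Z)\, .
$$

\subsection*{Projective spaces}
Take $X=\mathbb CP^m$ and $n=2m+1$, with $m\ge1$. Then $B=\mathbb CP^\infty$ and $\Aut_*(B)\simeq\{\pm1\}$. The stable homology of $B\Aut_*(\mathbb CP^m\vee\bigvee_gS^{2m+1})$ is that of $(A(\mathbb CP^\infty)_0)_{h\{\pm1\}}$. It does not depend on $m$.

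\section{Loose Ends}

\subsection*{Ranges}
Our theorems concern the limit over $g$. We have not proved a homological stability range for a general complex $X$. For the groups in Theorem \ref{thmC}, stability is known \cite{Sz1}. One expects a range in Theorem \ref{thmB} when $\Z[\pi_1X]$ has finite stable rank.

\subsection*{Poincar\'e complexes}
The proof depends on an imbalance. The $k$-th layer of the tower in \S5 contains one copy of $C^\vee$ and $k>1$ copies of $F$, and Theorem \ref{vanish} removes all such terms. For Poincar\'e complexes, duality identifies the two kinds of factor, so the layers need not vanish. The graph homology found by Berglund and Madsen \cite{BM} shows that they contribute rationally. The integral form of their theorem is not addressed here.

\end{document}
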